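\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}

\title{Rank two vector bundles on $\P^5$ with arbitrary Chern classes,
up to scaling, in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Indecomposable bundles of rank two are plentiful on $\P^2$ and $\P^3$
and scarce beyond. Hartshorne \cite{Ha74} conjectured that there are
none on projective spaces of large dimension; see \cite{OSS} for
background. On $\P^4$ there is the bundle of Horrocks and Mumford
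\cite{HM}. Mohan Kumar \cite{MK} constructed others in every positive
characteristic, including some with $c_1^2>4c_2$. On $\P^5$ the
published examples, due to Tango \cite{Ta} and to Kumar, Peterson and
Rao \cite{KPR}, are all in characteristic two. The introduction of
\cite{RR} gives a recent list of the known constructions.

This paper extends Mohan Kumar's theorem to $\P^5$ and determines which
Chern classes occur there, up to scaling. Pulling back by a map
$\P^5\to\P^5$ given by forms of degree $m$ replaces $(c_1,c_2)$ by
$(mc_1,m^2c_2)$. We show that, up to this operation, every pair occurs,
and occurs in an unbounded family.

\begin{theorem}
Let $k$ be an algebraically closed field of characteristic $p>0$, and
let $c_1,c_2$ be any integers. There is an integer $m\geq1$ with the
following properties.
\begin{enumerate}
\item For every $\nu$ there is an indecomposable rank two bundle $E$ on
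$\P^5_k$ with Chern classes $(mc_1,m^2c_2)$ and $H^0(E(-\nu))\neq0$.
\item If $c_1^2<4c_2$, there is also a stable rank two bundle on
$\P^5_k$ with Chern classes $(mc_1,m^2c_2)$.
\end{enumerate}
If $c_1^2=4c_2$, one can take $m=1$.
\end{theorem}

Thus, in every positive characteristic, $\P^5$ carries indecomposable
rank two bundles with $c_1^2>4c_2$. It also carries infinitely many
with $c_1=c_2=0$. The inequality in the second part is necessary for
stability \cite[\S3]{Ha80}. Twists and finite pull-backs multiply
$c_1^2-4c_2$ by nonzero squares, so no finite list of bundles yields
all of ours by those operations.

Two ideas come from earlier work. As in \cite{MK91,MK}, we apply
Serre's construction to multiple structures whose equations use the
additivity of $p$-th powers. As in \cite{Ta,KPR}, we reach projective
space by extracting $p$-power roots of forms. The new ingredient is a
family of plane complete intersections over a four dimensional cone.
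The equation of the cone is only needed modulo a power of one plane
coordinate, so we can take that coordinate to be a root of the
equation. This constrains the degrees of the forms, and we use strong
approximation to meet the constraint.

\section{General remarks}

We use Serre's construction in the following form (see
\cite[I.5.1]{OSS}; the proof works in any characteristic). Let
$C\subset\P^5$ be a local complete intersection of codimension two,
not necessarily reduced, with
$\bigwedge^2(\cI_C/\cI_C^2)\cong\cO_C(-c)$. Then there is an exact
sequence
\begin{equation}\label{serre}
0\to\cO\to E\to\cI_C(c)\to0
\end{equation}
in which $E$ is a rank two bundle with $c_1(E)=c$ and $c_2(E)=\deg C$.

The first lemma will produce $C$. Let $X,Y$ be the coordinates of
$\A^2$, and let $B$ be an open subscheme of a hypersurface
$\{R=0\}\subset\A^r$. Let $Z\subset B\times\A^2$ be a closed subscheme
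whose ideal $\cI$ is locally generated by a regular sequence of length
two. Assume that $Z$ has support $B\times\{0\}$ and that $Y^M\in\cI$.

\begin{lemma}\label{transfer}
Let $U$ be a smooth variety and $\pi:U\to\A^r\times\A^2$ a morphism
such that $\pi^*Y^{2M}$ divides $\pi^*R$. Suppose that
$S=\{\pi^*X=\pi^*Y=0\}$ has codimension two and that
$\pi(S)\subset B\times\{0\}$. Then $Z'=\pi^{-1}(Z)$ is a closed local
complete intersection in $U$ with support $S$. Near a point of $S$ it
is defined by the pull-backs of any lifts of two local generators of
$\cI$. Its conormal bundle is $\pi^*(\cI/\cI^2)$.
\end{lemma}

\begin{proof}
The locally closed subscheme $Z'$ has support $S$, so it is closed.
Let $\cJ$ be its ideal. If $F,G$ lift local generators of $\cI$, then
locally $\cJ=(\pi^*R,\pi^*F,\pi^*G)$. Since $\pi^*Y^M\in\cJ$, we have
$\pi^*R\in\cJ^2$. Nakayama's lemma gives $\cJ=(\pi^*F,\pi^*G)$, and
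these form a regular sequence because $S$ has codimension two. Again
because $\pi^*R\in\cJ^2$, pulling back functions gives a well defined
surjection $\pi^*(\cI/\cI^2)\to\cJ/\cJ^2$. Both sheaves are locally
free of rank two on $Z'$, so it is an isomorphism.
\end{proof}

The second lemma will produce the degrees. It rests on the following
case of the strong approximation theorem \cite[Theorem 7.12]{PR}. Let
$G$ be the spin group of a nondegenerate ternary quadratic form over
$\Q$ which is isotropic over $\Q_p$. Then $G(\Q)$ is dense in the
restricted product $G(\R)\times\prod'_{\ell\neq p}G(\Q_\ell)$.

\begin{lemma}\label{arith}
Let $H,L$ be positive integers such that $-H$ is a square in $\Q_p$.
\begin{enumerate}
\item On the real ellipse $\rho^2=4H\epsilon(1-\epsilon)$, the rational
points with $\epsilon\in L\Z[1/p]$ are dense.
\item Let $D\neq0$ be an integer, and let $\Sigma$ be the surface
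\[
\rho^2-Dy^2=4H\epsilon(1-\epsilon).
\]
Consider its rational points for which $\epsilon\in L\Z[1/p]$ and
$H\epsilon(1-\epsilon)$ is not a rational square. Their closure in
$\Sigma(\R)$ contains a neighbourhood of the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $K=\Q(\sqrt{-H})$ and $z=1-2\epsilon+\rho/\sqrt{-H}$. This
identifies the ellipse with the unit circle, and its rational points
with the elements of norm one in $K$. We have
$4\epsilon=(1-z)(1-\bar z)$. The prime $p$ splits in $K$. Let $\varpi$
generate a positive power of one prime above $p$. Then
$\varpi/\bar\varpi$ is a unit of $\cO_K[1/p]$ of norm one and infinite
order. Some positive power of it is congruent to $1$ modulo $2L$ in
that ring. The powers of this last element are dense in the circle and
have $\epsilon\in L\Z[1/p]$.

(2) Write the equation as $\rho^2-Dy^2+H(1-2\epsilon)^2=H$. The left
side is a nondegenerate form in $\rho,y,1-2\epsilon$, isotropic over
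$\Q_p$. Its spin group $G$ acts on $\Sigma$. Let $o\in\Sigma$ be the
point $\rho=y=\epsilon=0$. The map $g\mapsto go$ is smooth, hence open
on points over each completion of $\Q$. Over each completion, $\rho$
and $y$ are analytic coordinates on $\Sigma$ near $o$.

For $\ell\neq p$ put
\[
U_\ell=\{g\in G(\Q_\ell):\epsilon(go)\in L\Z_\ell\}.
\]
This is an open neighbourhood of the identity, and it contains
$G(\Z_\ell)$ for almost all $\ell$. Fix a prime $\ell_0\nmid2pD$. The
form $\rho^2-Dy^2$ represents a quadratic nonresidue modulo $\ell_0$.
By scaling, it takes nonsquare values in $\Q_{\ell_0}$ arbitrarily near
$o$. We may therefore shrink $U_{\ell_0}$ to a nonempty open set on
which the value of $\rho^2-Dy^2$ at $go$ is a nonsquare.

By strong approximation, the elements of $G(\Q)$ lying in every
$U_\ell$ are dense in $G(\R)$. The corresponding points $go$ have the
required properties.
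\end{proof}

\section{The construction}\label{construction}

Let $q>1$ be a power of $p$, and put
\[
n=q^2-q-1,\qquad M=q^2+q.
\]
On $\A^5$, with coordinates $x_1,x_2,u_1,u_2,W$, let
\[
f=x_1u_2-x_2u_1,\qquad R=f-W^{q-1}.
\]
Let $B$ be the hypersurface $R=0$ with the origin removed. It is a
smooth irreducible fourfold, covered by the four open sets
$x_i\neq0$ and $u_i\neq0$. On $B\times\A^2$ put
\[
\eta=x_1X+x_2Y,\qquad \xi=u_1X+u_2Y,\qquad
\sigma=\eta^{q+1}-W^q\xi^q .
\]
Over $f\neq0$ consider the subscheme with ideal $(\sigma,\xi^{q^2})$.
Let $Z$ be its schematic closure in $B\times\A^2$, with ideal $\cI$.
Clearly $\cI\subset(X,Y)$. The claims below are proved in
Section~\ref{proofs}.

\begin{claim}\label{flat}
The scheme $Z$ is finite and flat over $B$ of degree $q^2(q+1)$. The
ideal $\cI$ is locally generated by a regular sequence of length two,
and it contains $X^M$ and $Y^M$.
\end{claim}

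\begin{claim}\label{det}
The section $\delta=f^{-q^2}\,\sigma\wedge\xi^{q^2}$, defined over
$f\neq0$, extends to a generator of $\bigwedge^2(\cI/\cI^2)$ on all of
$Z$.
\end{claim}

We now introduce a grading. Given real numbers $a,b,w$, put
\begin{equation}\label{de}
e=\frac{q(a+b)+q^2w}{2q+1},\qquad
d=\frac{(q+1)(a+b)+nw}{2q+1}.
\end{equation}
Then $d+e-a-b=(q-1)w$ and $(q+1)e=q(w+d)$. Hence $R$, $\eta$, $\xi$ and
$\sigma$ are homogeneous for the weights
\[
\begin{array}{ccccccc}
X&Y&x_1&x_2&u_1&u_2&W\\ \hline
a&b&e-a&e-b&d-a&d-b&w
\end{array}
\]
and $\delta$ has weight
\begin{equation}\label{c}
c=(q+1)e+q^2(a+b-e).
\end{equation}
Call $(a,b,w)$ \emph{admissible} if $a,b,w>0$ and
\[
\max(a,b)<\min(d,e),\qquad 2Mb\leq(q-1)w.
\]

Take an admissible triple. Suppose that, for some power $Q$ of $p$ and
some integer $j$,
\begin{equation}\label{integral}
\frac{b}{(q-1)w}=\frac jQ,\qquad a,b,d,e,w\in Q\Z .
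\end{equation}
Let $z_0,\dots,z_5$ be the coordinates of $\P^5$, and substitute
\begin{gather*}
X=z_0^a,\qquad x_1=z_1^{e-a},\qquad x_2=z_2^{e-b},\\
u_1=z_3^{d-a},\qquad u_2=z_4^{d-b},\qquad W=z_5^w.
\end{gather*}
All the exponents are divisible by $Q$. So $R$ becomes $R_0^Q$ for a
nonzero form $R_0$ in $z_1,\dots,z_5$. We complete the substitution by
setting
\[
Y=R_0^j,
\]
which has degree $b$. This defines a map
$\pi:\A^6\setminus\{0\}\to\A^5\times\A^2$ compatible with the gradings.
From now on we omit $\pi^*$ from the notation for functions.

The hypotheses of Lemma~\ref{transfer} hold. First, $2Mj\leq Q$, so
$Y^{2M}$ divides $R$. Next, $X$ and $Y$ have no common factor. Finally,
at a point of $\A^6\setminus\{0\}$ where $X=Y=0$, we have $R=0$, and
one of $z_1,\dots,z_5$ is nonzero. Such a point maps into
$B\times\{0\}$.

Therefore $\pi^{-1}(Z)$ is the punctured cone over a local complete
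intersection $C\subset\P^5$ of codimension two, and
$\cI_C\subset(X,Y)$. By Claim~\ref{det},
$\bigwedge^2(\cI_C/\cI_C^2)\cong\cO_C(-c)$. Let $E=E(a,b,w)$ be the
bundle given by (\ref{serre}).

\begin{claim}\label{degree}
We have $\deg C=q^2(q+1)ab$.
\end{claim}

\begin{claim}\label{nonsplit}
The bundle $E$ is indecomposable.
\end{claim}

\begin{claim}\label{stable}
If $0<c<2\min(a,b)$, then $E$ is stable.
\end{claim}

\subsection{Computation of Chern classes}

Put $H=qn=(q+1)^3-(2q+1)^2$. From (\ref{de}), (\ref{c}) and
Claim~\ref{degree} we get
\begin{equation}\label{chern}
c_1(E)=c=\frac{q\bigl((q+1)^2(a+b)-Hw\bigr)}{2q+1},\qquad
c_2(E)=q^2(q+1)ab.
\end{equation}
For example, take $q=2$, $Q=32$, $j=1$ and $(a,b,w)=(160,160,5120)$.
Then $c_1(E)=-2944$ and $c_2(E)=307200$, so $c_1(E)^2>4c_2(E)$.

Regard $\Delta=c^2-4q^2(q+1)ab$ as a quadratic form in $a,b,w$, and set
\[
\rho=\frac cq-\frac{2(2q+1)}{q+1}\,b,\qquad
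\epsilon=\frac b{(q+1)w}.
\]
Then $\rho,b,w$ are linear coordinates, defined over $\Q$, on the space
of triples. Solve the first formula of (\ref{chern}) for $a$,
substitute in $\Delta$ and complete the square. The result is
\begin{equation}\label{disc}
\Delta=q^2\bigl(\rho^2-4H\epsilon(1-\epsilon)w^2\bigr),\qquad
c=q\bigl(\rho+2(2q+1)\epsilon w\bigr).
\end{equation}

At the point $w=1$, $\rho=\epsilon=0$ we have $b=0$ and
$a=qn/(q+1)^2>0$. Moreover
\[
d-a=\frac{n-qa}{2q+1}>0,\qquad e-a=\frac{q^2-(q+1)a}{2q+1}>0 .
\]
By continuity and homogeneity there is a $\kappa>0$ such that every
triple with
\begin{equation}\label{region}
w>0,\qquad |\rho|<\kappa w,\qquad 0<\epsilon<\kappa
\end{equation}
is admissible and has $b<a$.

\subsection{Proof of the theorem}

Take $q=p^4$. Then $-H=q(1+q-q^2)$ is a square in $\Q_p$, including
when $p=2$. So Lemma~\ref{arith} applies, and we use it with $L=q-1$.
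Let $D=c_1^2-4c_2$.

Write $h=4H\epsilon(1-\epsilon)$. Call $\epsilon$ \emph{small} if
\[
0<\epsilon<\min(\kappa,1),\qquad 2(2q+1)\epsilon<\sqrt h<\kappa .
\]
This holds for all positive $\epsilon$ close enough to zero. Given a
small $\epsilon\in(q-1)\Z[1/p]$, write $(q+1)\epsilon/(q-1)=j/Q$ with
$Q$ a power of $p$. In the plane $b=(q+1)\epsilon w$, let $\Lambda$ be
the rank two lattice defined by $a,b,d,e,w\in2Q\Z$. Every admissible
point of $\Lambda$ satisfies (\ref{integral}). It therefore gives an
indecomposable bundle $E$, with $c$ even.

Suppose that $\Delta=m^2D$ at such a point and that $mc_1$ is even.
Put $t=(mc_1-c)/2$. Then $E(t)$ has Chern classes $(mc_1,m^2c_2)$, and
(\ref{serre}) shows that $H^0(E(t-\nu))\neq0$ for $\nu\leq t$. For the
first part of the theorem it is thus enough to find admissible points
of $\Lambda$ with $\Delta=m^2D$ and $c\to-\infty$.

\medskip\noindent\emph{The case $D=0$.}
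Here $c_1$ is even, and we take $m=1$. Lemma~\ref{arith}(1) gives a
small $\epsilon\in(q-1)\Z[1/p]$ with $\sqrt h$ rational. The ray
$\rho=-\sqrt h\,w$, $w>0$, lies in the region (\ref{region}) and
contains infinitely many points of $\Lambda$. By (\ref{disc}), along
this ray $\Delta=0$ and $c\to-\infty$.

\medskip\noindent\emph{The case $D\neq0$.}
Consider the open subset of $\Sigma(\R)$ where $\epsilon$ is small and
$y\neq0$. If $D<0$, impose the further open condition
\begin{equation}\label{window}
0<q\bigl(\rho+2(2q+1)\epsilon\bigr)<2(q+1)\epsilon .
\end{equation}
This set has points arbitrarily near the origin. For $D>0$, take
$\rho^2=2h$ and let $\epsilon\to0$. For $D<0$, choose $\rho$ satisfying
(\ref{window}). Then $\rho=O(\epsilon)$, so $\rho^2<h$ for $\epsilon$
near zero, and we can solve for a real $y\neq0$. By
Lemma~\ref{arith}(2), the set contains a rational point
$(\rho_0,y_0,\epsilon)$ with $\epsilon\in(q-1)\Z[1/p]$ and $h$ not a
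square.

Choose a positive integer $\lambda$ such that the point
$P_0:(\rho,w)=(\lambda\rho_0,\lambda)$ lies in $\Lambda$ and
$m=q\lambda|y_0|$ is an even integer. By (\ref{disc}),
$\Delta(P_0)=m^2D$.

If $D<0$, then $|\rho_0|<\sqrt h<\kappa$. So $P_0$ is admissible and
has $b<a$. Condition (\ref{window}) says that $0<c<2b$ at $P_0$.
Claim~\ref{stable} now gives the second part of the theorem.

For the first part, identify the rational points of the plane with the
real quadratic field $\Q(\sqrt h)$ by $(\rho,w)\mapsto\rho-w\sqrt h$.
Then $\Delta/q^2$ is the norm. By the unit theorem, applied to the
order preserving $\Lambda$, there is a unit $v>1$ of norm one with
$v\Lambda=\Lambda$. The points $\pm v^iP_0$ lie in $\Lambda$ and have
$\Delta=m^2D$. With the appropriate sign, as $i\to\infty$ they satisfy
\[
\rho-w\sqrt h\to-\infty,\qquad \rho+w\sqrt h\to0 .
\]
Hence $w\to+\infty$ and $\rho/w\to-\sqrt h$. For large $i$ these points
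lie in the region (\ref{region}), and $c\to-\infty$ by (\ref{disc}).
This proves the theorem, granting the claims.

\section{Proofs of the claims}\label{proofs}

\begin{enumerate}
\item Put $A=W^q$, so that $f^q=A^{q-1}$ on $B$ and
$\sigma=\eta^{q+1}-A\xi^q$.

Over $f\neq0$, the forms $\xi,\eta$ are coordinates on $\A^2$. The
quotient by $(\sigma,\xi^{q^2})$ is therefore free of rank $q^2(q+1)$.
In this quotient
\[
\eta^{q^2+q}=A^q\xi^{q^2}=0,\qquad
\eta^{q^2}\xi^q=A^{-1}\eta^{q^2+q+1}=0 .
\]
So every linear form $s\eta+t\xi$ satisfies
\begin{equation}\label{nil}
(s\eta+t\xi)^M=s^{q^2}\eta^{q^2}(s^q\eta^q+t^q\xi^q)=0 .
\end{equation}

Over each of the four charts of $B$ we shall give two equations
defining a finite flat scheme which agrees with $Z$ over a dense open
set. By flatness, that scheme is the schematic closure, and so equals
$Z$ over the whole chart. The two equations form a regular sequence
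because $B\times\A^2$ is smooth. Flatness and (\ref{nil}) then give
$X^M,Y^M\in\cI$.

\emph{The charts $x_i\neq0$.} Here there are linear coordinates
$\eta,\zeta$ on $\A^2$ with
\[
\xi=\beta\eta+f\zeta .
\]
Namely, $(\beta,\zeta)$ is $(u_1/x_1,\,Y/x_1)$ or
$(u_2/x_2,\,-X/x_2)$. Put
\[
\theta=\eta-A\beta^q,\qquad \tau=\zeta^q-\beta^{q^2}\theta,\qquad
g=\beta^{q^3}\eta^q+\zeta^q\tau^{q-1}.
\]
Then
\[
\sigma=\eta^q\theta-A^q\zeta^q=\theta^{q+1}-A^q\tau .
\]
Since $A^{q(q-1)}=f^{q^2}$, it follows that
\[
\theta^{q^2}=\theta(\theta^{q+1})^{q-1}\equiv
f^{q^2}\theta\tau^{q-1}\pmod\sigma .
\]
Substituting $\eta^{q^2}=\theta^{q^2}+A^{q^2}\beta^{q^3}$ in
$\xi^{q^2}=\beta^{q^2}\eta^{q^2}+f^{q^2}\zeta^{q^2}$, we obtain
\[
\xi^{q^2}\equiv f^{q^2}\bigl(\zeta^{q^2}+\beta^{q^2}\theta\tau^{q-1}
+A^q\beta^{q^3+q^2}\bigr)\pmod\sigma .
\]
The expression in parentheses equals $g$, because
\[
\beta^{q^2}\theta=\zeta^q-\tau,\qquad
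\tau^q=\zeta^{q^2}-\beta^{q^3}\eta^q+A^q\beta^{q^3+q^2}.
\]
Thus
\begin{equation}\label{key}
\xi^{q^2}\equiv f^{q^2}g\pmod\sigma ,
\end{equation}
and $(\sigma,g)=(\sigma,\xi^{q^2})$ over $f\neq0$.

Give $\eta$ weight $q$, give $\zeta$ weight $2$, and give the functions
on $B$ weight zero. The unique terms of highest weight in $\sigma$ and
$g$ are then $\eta^{q+1}$ and $\zeta^{q^2}$. These are monic and
coprime. So the quotient by $(\sigma,g)$ is free, with basis
$\eta^r\zeta^s$ for $0\leq r\leq q$ and $0\leq s<q^2$. Hence
$\cI=(\sigma,g)$ over this chart.

\emph{The charts $u_i\neq0$.} Here there are linear coordinates
$\xi,\omega$ with
\[
\eta=\alpha\xi+f\omega .
\]
Namely, $(\alpha,\omega)$ is $(x_1/u_1,\,-Y/u_1)$ or
$(x_2/u_2,\,X/u_2)$. Put $T=\eta+\alpha^{q^2-q}\omega^q$ and
\[
P=\xi^q-\omega^q\sum_{r=1}^{q-1}A^{q-1-r}\alpha^{q(r-1)}T^r .
\]
This polynomial is monic of degree $q$ in $\xi$. So the quotient by
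$(P,\omega^M)$ is free of rank $qM=q^2(q+1)$.

Over the dense open set $\alpha f\neq0$, the previous computation
applies with $\beta=1/\alpha$ and $\zeta=-\omega/\alpha$. It gives
$\tau=\alpha^{-q^2-q}(A-\alpha^qT)$, and hence
\[
\alpha^{q^3}g=\eta^q-\omega^q(A-\alpha^qT)^{q-1}=\alpha^qP .
\]
For the last equality we used $\eta^q=\alpha^q\xi^q+A^{q-1}\omega^q$
and the identity $(s-t)^{q-1}=\sum_{r=0}^{q-1}s^{q-1-r}t^r$, valid in
characteristic $p$. Together with (\ref{nil}), this shows that
$(P,\omega^M)\subset\cI$ over $\alpha f\neq0$. The two quotients are
free of the same rank there, so the inclusion is an equality. Hence
$\cI=(P,\omega^M)$ over the whole chart.

\item Over the chart $x_i\neq0$, formula (\ref{key}) shows that
$\delta$ extends to the generator $\sigma\wedge g$. By flatness, the
extensions for $i=1,2$ agree on the overlap. The remaining locus
$x_1=x_2=0$ has codimension two in $B$, since $W$ also vanishes on it.

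Over a chart $u_i\neq0$, write $\delta=\mu\,(P\wedge\omega^M)$. Then
$\mu$ is a unit of $\cO_Z$ away from this locus. Now $\cO_Z$ is a
locally free module over the smooth variety $B$. So $\mu$ and
$\mu^{-1}$ both extend across the locus, and their product remains $1$.
Thus $\delta$ extends to a generator everywhere.

\item The schemes $C$ and $\{X=Y=0\}$ have the same support, and the
second has degree $ab$. As a set, $\{X=Y=f=0\}$ equals $\{X=W=f=0\}$,
which has codimension three. So $f$ is a unit in the local ring $O$ of
$\P^5$ at any generic point of $C$. In $O$ we therefore have
$(\xi,\eta)=(X,Y)$. By Lemma~\ref{transfer}, the ideal of $C$ is
$(\sigma,\xi^{q^2})$. Additivity of intersection multiplicities gives
\begin{align*}
\operatorname{length}O/(\sigma,\xi^{q^2})
&=q^2\operatorname{length}O/(\eta^{q+1},\xi)\\
&=q^2(q+1)\operatorname{length}O/(X,Y).
\end{align*}
The claim follows on summing over the components.

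\item Let $\Pi$ be the plane $z_3=z_4=z_5=0$. On it
$u_1=u_2=W=Y=0$. Where $x_i\neq0$ we have $\beta=0$, so the equations
$\sigma,g$ restrict to $(x_1X)^{q+1}$ and $\zeta^{q^2}$. Here $\zeta=0$
if $i=1$, and $\zeta=-X/x_2$ if $i=2$. At the remaining point of $\Pi$
we have $X\neq0$, so this point is not on $C$. Therefore
\[
\cI_C\cdot\cO_\Pi=X^{q+1}\cdot(x_1^{q+1},X^n).
\]

Suppose that $E$ splits. Then $\cI_C$ is generated by two forms whose
degrees add up to $c$. Their restrictions to $\Pi$ are $X^{q+1}F$ and
$X^{q+1}G$, where $F,G$ define the same nonempty finite scheme as
$x_1^{q+1},X^n$. The homogeneous ideal of a complete intersection is
saturated, so $(F,G)=(x_1^{q+1},X^n)$. Comparing the degrees of the
generators, we get
\[
c=2(q+1)a+(q+1)(e-a)+na=(q+1)e+q^2a .
\]
By (\ref{c}) this means $e=b$, which contradicts admissibility.

\item We must show that $H^0(E(-t))=0$ for every integer $t\geq c/2$.
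Since $c>0$, we have $H^0(\cO(-t))=0$. A form vanishing on $C$ belongs
to the saturated ideal $(X,Y)$, so if it is nonzero its degree is at
least $\min(a,b)$. But $c-t\leq c/2<\min(a,b)$, so
$H^0(\cI_C(c-t))=0$. Now use (\ref{serre}).
\end{enumerate}

\section{Remaining cases}

The theorem leaves three questions open. The first is the exact set of
Chern classes. Some factor $m$ is needed in general, because
Riemann--Roch imposes congruences on $(c_1,c_2)$. Our argument gives no
bound for $m$ when $c_1^2\neq4c_2$.

The second is the case of $\P^6$ and beyond, where Hartshorne's
conjecture is not affected by our result. Lemma~\ref{transfer} holds in
every dimension. However, we have not found a family like $Z$ over a
hypersurface of dimension greater than four that gives a nonsplit
bundle.

The third is characteristic zero. Both the identity (\ref{key}) and the
existence of the root $R_0$ depend on the Frobenius map, and we obtain
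no new bundles over the complex numbers.

\begin{thebibliography}{MK97}

\bibitem[Ha74]{Ha74} R.~Hartshorne, Varieties of small codimension in
projective space, \emph{Bull. Amer. Math. Soc.} 80 (1974), 1017--1032.

\bibitem[Ha80]{Ha80} R.~Hartshorne, Stable reflexive sheaves,
\emph{Math. Ann.} 254 (1980), 121--176.

\bibitem[HM]{HM} G.~Horrocks and D.~Mumford, A rank 2 vector bundle on
$\P^4$ with 15,000 symmetries, \emph{Topology} 12 (1973), 63--81.

\bibitem[KPR]{KPR} N.~Mohan Kumar, C.~Peterson and A.~P.~Rao,
Construction of low rank vector bundles on $\P^4$ and $\P^5$,
\emph{J. Algebraic Geom.} 11 (2002), 203--217.

\bibitem[MK91]{MK91} N.~Mohan Kumar, Smooth degeneration of complete
intersection curves in positive characteristic, \emph{Invent. Math.}
104 (1991), 313--319.

\bibitem[MK97]{MK} N.~Mohan Kumar, Construction of rank two vector
bundles on $\P^4$ in positive characteristic, \emph{Invent. Math.} 130
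(1997), 277--286.

\bibitem[OSS]{OSS} C.~Okonek, M.~Schneider and H.~Spindler,
\emph{Vector Bundles on Complex Projective Spaces}, Progress in
Mathematics 3, Birkh\"auser, 1980.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic Groups
and Number Theory}, Academic Press, 1994.

\bibitem[RR]{RR} Z.~Ran and J.~Rathmann, A family of indecomposable
rank-$n$ vector bundles on $\P^n\times\P^n$ in positive
characteristics, arXiv:2503.24339.

\bibitem[Ta]{Ta} H.~Tango, On morphisms from projective space $\P^n$ to
the Grassmann variety $Gr(n,d)$, \emph{J. Math. Kyoto Univ.} 16 (1976),
201--207.

\end{thebibliography}
\end{document}
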